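\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathrm{C}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ZZ}{\mathcal{Z}}

\begin{document}
\title[Amenability of gauge groups]{Amenability of gauge groups and of unitary groups of nuclear C*-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the group of continuous maps from a compact Hausdorff space to a compact Lie group is amenable in the uniform topology, as is the gauge group of every principal bundle with such a base and structure group. This solves the problem of Carey and Grundling for continuous gauge groups, whose answer was known in dimension one. As a consequence, the unitary group of a direct limit of type I C*-algebras is amenable in the norm topology. We also prove the conjecture of Alekseev, Schmidt, and Thom for all unital $\ZZ$-stable C*-algebras: the unitary group is amenable in norm if and only if the algebra is nuclear and each of its nonzero quotients has a tracial state. For arbitrary unital C*-algebras we show that these two conditions characterize strong amenability.
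\end{abstract}

\maketitle

\section{Introduction}
The notion of amenability connects C*-algebras with topological groups in several ways. A topological group is \emph{amenable} if each of its continuous affine actions on a nonempty compact convex set has a fixed point. It is \emph{extremely amenable} if the same holds for all continuous actions on nonempty compact Hausdorff spaces. It was shown in \cite{Paterson} that a unital C*-algebra $A$ is nuclear exactly when its unitary group $\U(A)$ is amenable in the weak topology. Much less is known about the norm topology, even for $A=\C(X,\M_n)$. In that case $\U(A)$ is a gauge group, and one arrives at the following problem of Carey and Grundling (\cite{Carey-Grundling}; see also \cite{Pestov}).

\begin{problem}\label{prob}
Let $X$ be a compact manifold and let $K$ be a compact Lie group, for instance $\mathrm{SU}(n)$. Is $\C(X,K)$ amenable in the topology of uniform convergence?
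\end{problem}

In \cite{Carey-Grundling} amenability was obtained for a coarser topology. For the uniform topology, the work of Malliavin and Malliavin \cite{Malliavin} gives a positive answer when $X$ is an interval or a circle. Their invariant means are limits of Wiener measures, so the method is tied to dimension one. To our knowledge the problem has remained open even for maps from a square to $\mathrm{SU}(2)$.

In this paper we solve Problem \ref{prob} and study the corresponding question for other C*-algebras. A unital C*-algebra has the \emph{QTS property} if each of its nonzero quotients has a tracial state. Alekseev, Schmidt, and Thom \cite{AST} proposed the following:

\begin{conjecture}\label{conj}
The unitary group of a unital C*-algebra $A$ is amenable in the norm topology if and only if $A$ is nuclear and has the QTS property.
\end{conjecture}

They confirmed it for simple, separable, stably finite algebras that absorb the Jiang-Su algebra $\ZZ$, satisfy the UCT, and have torsion-free $\mathrm K_0$-group. Their proof uses classification to reach one-dimensional building blocks. Such blocks are not available in general, even for $\ZZ$-stable AH-algebras \cite{Tikuisis}. Ozawa showed in \cite{Ozawa-Dixmier} that nuclearity together with the QTS property is equivalent to symmetric amenability. In \cite{Ozawa-unitary} he proved a weaker form of the conjecture (skew-amenability in the weak topology) for simple monotracial algebras.

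For any C*-algebra $A$ we denote by $\U(A)$ the group of unitaries in $1+A\subseteq\widetilde A$, with the norm topology. For unital $A$ we identify it with the usual unitary group. Its identity component is denoted by $\U_0(A)$.

\begin{definition}\label{def: E}
Let $\mathcal E$ be the smallest class of C*-algebras such that:
\begin{itemize}
\item[(i)] $\mathcal E$ contains the type I C*-algebras;
\item[(ii)] $\mathcal E$ contains the unital nuclear $\ZZ$-stable C*-algebras with the QTS property;
\item[(iii)] if $I$ is an ideal of $A$ and $I,A/I\in\mathcal E$ then $A\in\mathcal E$;
\item[(iv)] if every finite subset of $A$ lies arbitrarily close to a sub-C*-algebra that belongs to $\mathcal E$ then $A\in \mathcal E$.
\end{itemize}
\end{definition}

Our results are collected in the next theorem.

\begin{theorem}\label{thm: main}
\leavevmode
\begin{itemize}
\item[(i)] Let $X$ be a compact Hausdorff space and let $K$ be a compact Lie group. The gauge group of every principal $K$-bundle over $X$, and in particular $\C(X,K)$, is amenable in the uniform topology.
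\item[(ii)] $\U(A)$ is amenable for every $A\in\mathcal E$. Conjecture \ref{conj} holds for all direct limits of type I C*-algebras and for all $\ZZ$-stable C*-algebras.
\item[(iii)] $\Aut(\ZZ)$ is extremely amenable in the point-norm topology.
\end{itemize}
Moreover, an arbitrary unital C*-algebra is strongly amenable if and only if it is nuclear and has the QTS property.
\end{theorem}

The idea behind the first part comes from Santiago's paper \cite{Santiago}. He showed that tensoring with a suitable projectionless algebra with trivial K-groups, such as the Razak-Jacelon algebra $\mathcal W$, makes $\C(X)$ behave as if $X$ had dimension one. His proof raises the dimension one step at a time, and joins unitaries across boundaries by paths that exist because the second factor has no K-theory. Permanence properties then lead from cubes to all spaces and to type I algebras.

We follow this scheme, with the cone $\C_0(0,1]$ in place of $\mathcal W$. The cone is also projectionless and one-dimensional and has trivial K-groups, but it can be removed at the end by passing to a quotient. For groups, this means replacing $K$ by the group $PK$ of paths that start at the identity. The group $PK$ is amenable by the one-dimensional theorem, and its elements can be joined by paths that depend on their endpoints in a Lipschitz manner. These two properties pass together from a group $H$ to $\C([0,1],H)$.

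The second part covers all approximately subhomogeneous algebras, with no restriction on dimension growth or K-theory. Its $\ZZ$-stable case needs neither simplicity nor the UCT and has a separate proof. That proof combines approximate diagonals with free semicircular families, an idea due to Ozawa \cite{Ozawa-unitary}, and it also gives the third part. The analogue of the third part for UHF-algebras was proved in \cite{Fraisse}. The last statement of the theorem shows that symmetric amenability and Johnson's strong amenability \cite{Johnson} agree for unital C*-algebras. We do not settle Conjecture \ref{conj} outside $\mathcal E$, and we do not treat the version of Problem \ref{prob} for the $\C^\infty$-topology.

Section 2 contains two fixed point criteria and the results on approximate diagonals and semicircular families that we need. Theorem \ref{thm: main} is proved in Section 3. The solution of Problem \ref{prob} uses only Subsections 2.1 and 3.1.

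\section{Preliminary definitions and results}

\subsection{Amenable groups}
By a \emph{metric group} we mean a group with a bi-invariant metric $d$. Compact Lie groups and the groups $\U(A)$ are examples. Finite products and groups of maps are given the supremum metric. For a locally compact Hausdorff space $X$ we write $\C_0(X,K)$ for the group of continuous maps from $X$ to $K$ that tend to $1$ at infinity.

We use the following standard facts (see \cite{GH}). A metric group is amenable if and only if there is a left invariant mean on its bounded uniformly continuous functions. Compact groups and solvable groups are amenable. Amenability passes to open subgroups and to extensions. In particular:
\begin{itemize}
\item[(E)] If $q\colon G\to H$ is a continuous open homomorphism, not necessarily surjective, and $\ker q$ and $H$ are amenable, then $G$ is amenable.
\end{itemize}

\begin{definition}
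Let $G$ and $H$ be metric groups, let $F\subseteq G$, and let $\epsilon>0$. A map $J\colon H\to G$ is $(F,\epsilon)$-equivariant if for every $u\in F$ there is $\hat u\in H$ such that
\[
d(uJ(x),J(\hat ux))\le\epsilon\quad\text{for all }x\in H.
\]
\end{definition}

\begin{lemma}\label{lem: criterion}
Let $G$ be a metric group. Suppose that for every finite $F\subseteq G$ and every $\epsilon>0$ there is a uniformly continuous $(F,\epsilon)$-equivariant map from an amenable metric group to $G$. Then $G$ is amenable.
\end{lemma}
\begin{proof}
Let $J\colon H\to G$ be such a map and let $\mu$ be an invariant mean for $H$. For a bounded uniformly continuous function $f$ on $G$ put $\mu_{F,\epsilon}(f)=\mu(f\circ J)$. If $u\in F$ then
\[
|\mu_{F,\epsilon}(f(u\,\cdot))-\mu_{F,\epsilon}(f)|\le\sup\{|f(g)-f(g')| : d(g,g')\le\epsilon\}.
\]
Hence every weak* cluster point of the net $(\mu_{F,\epsilon})$ is an invariant mean.
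\end{proof}

Note that a continuous homomorphism is uniformly continuous, and that it is $(F,\epsilon)$-equivariant if each point of $F$ is within $\epsilon$ of a point of its range.

The next lemma is a form of the concentration argument of Gromov and Milman \cite{Gromov-Milman}. We give $\SO(N)$ the operator norm metric.

\begin{lemma}\label{lem: concentration}
Let $S$ be a subset of a metric group $G$. Suppose that for every finite $F\subseteq S$ and every $\epsilon>0$ there are $m$ and $L$ such that, for all large $N$, there is an $L$-Lipschitz $(F,\epsilon)$-equivariant map $\SO(N)^m\to G$. Then every continuous action of $G$ on a nonempty compact Hausdorff space $Y$ has a point fixed by $S$.
\end{lemma}
\begin{proof}
In the Hilbert-Schmidt metric the Ricci curvature of $\SO(N)^m$ is $(N-2)/4$, and this metric dominates ours. By the Poincar\'e inequality, the variance of a real $1$-Lipschitz function with respect to Haar measure is therefore $O(1/N)$.

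Fix $y\in Y$, a finite set $F\subseteq S$, functions $f_1,\dots,f_r\in\C(Y,\R)$, and $\gamma>0$. The functions $g\mapsto f_l(gy)$ are bounded and uniformly continuous. So for some $\Lambda>0$ they are within $\gamma$ of $\Lambda$-Lipschitz functions $\psi_l$. Take $J$ as in the hypothesis with $\epsilon=\gamma/\Lambda$. The functions $\psi_l(J(x))$ and $\psi_l(J(\hat ux))$ have the same mean, and their variances are $O(1/N)$. For large $N$ there is therefore a point $x$ at which they differ by at most $\gamma$, for all $l$ and all $u\in F$. Then $z=J(x)y$ satisfies $|f_l(uz)-f_l(z)|\le4\gamma$ for all $l$ and all $u\in F$. The lemma follows by compactness of $Y$.
\end{proof}

For a compact Lie group $K$ set $PK=\{x\in\C([0,1],K) : x(0)=1\}$. The following is the theorem of Malliavin and Malliavin (\cite{Malliavin}; see also \cite{Pestov}). We recall its proof.

\begin{proposition}\label{prop: paths}
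The group $PK$ is amenable.
\end{proposition}
\begin{proof}
Let $B$ be Brownian motion in the Lie algebra of $K$, for an $\Ad$-invariant inner product. Let $\mu_r$ be the law on $PK$ of the solution of the Stratonovich equation $dx=r(\circ\, dB)x$, $x(0)=1$. If $h\in PK$ is smooth then $hx$ solves the same equation with $B$ replaced by
\[
\int_0^t\Ad(h)\,dB+\frac1r\int_0^th'h^{-1}\,ds.
\]
The first term is again a Brownian motion. By the Cameron-Martin theorem the total variation of $h\mu_r-\mu_r$ tends to $0$ as $r\to\infty$. Since smooth paths are dense in $PK$, a weak* cluster point of $(\mu_r)$ is an invariant mean on the bounded uniformly continuous functions.
\end{proof}

\subsection{Approximate diagonals}
Let $A$ be a unital C*-algebra. We regard the projective tensor product $A\hat\otimes A$ as a Banach algebra with product $(a\otimes b)(c\otimes d)=ac\otimes db$. It acts contractively on $A$ by $(a\otimes b)\cdot x=axb$, and the flip $\sigma$ is an isometric anti-automorphism. For $u\in\U(A)$ put $[u]=u\otimes u^*$. Then $[uv]=[u][v]$ and $\sigma[u]=[u^*]$.

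An \emph{approximate diagonal} is a bounded net $(\Delta_i)$ such that $\Delta_i\cdot1\to1$ and $\|[u]\Delta_i-\Delta_i\|\to0$ for all $u\in\U(A)$. The algebra $A$ is \emph{strongly amenable} if it has an approximate diagonal in the convex hull of $\{[u] : u\in \U(A)\}$. We need two known theorems.
\begin{itemize}
\item[(H)] If $A$ is nuclear then it has an approximate diagonal in the convex hull of $\{a\otimes a^* : \|a\|\le1\}$ (\cite[Theorem 3.1]{Haagerup}, combined with Mazur's theorem).
\item[(O)] If $A$ has the QTS property and $\sup_\tau|\tau(a)|<\gamma$, where $\tau$ runs over the tracial states, then some convex combination of unitary conjugates of $a$ has norm less than $\gamma$ (\cite[Theorem 1]{Ozawa-Dixmier}).
\end{itemize}

\begin{lemma}\label{lem: diagonal}
Let $A$ be a unital nuclear C*-algebra with the QTS property. Let $F\subseteq\U(A)$ be finite and let $\delta>0$. Then there are self-adjoint elements $b_1,\dots,b_n\in A$ with $\sum_\alpha b_\alpha^2=1$ such that $T=\sum_\alpha b_\alpha\otimes b_\alpha$ satisfies
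\[
\|T\|\le1+\delta,\qquad\|[u]T-T\|\le\delta,\qquad\|T[u]-T\|\le\delta
\]
for all $u\in F$.
\end{lemma}
\begin{proof}
Put $\gamma=\delta/5$. By (H) there is $\Delta=\sum_ia_i\otimes a_i^*$ with $\|\Delta\|\le1$, $\|\Delta\cdot1-1\|<\gamma$, and $\|[u]\Delta-\Delta\|<\gamma$ for $u\in F\cup F^*$. The elements $c=\sum_ia_i^*a_i$ and $\Delta\cdot 1$ agree on tracial states. By (O) there is a convex combination $\sum_lt_lv_l^*cv_l$, with $v_l\in\U(A)$, at distance less than $\gamma$ from $1$. Replace $\Delta$ by $\Delta\sum_lt_l[v_l]$. This preserves the form of $\Delta$ and the three estimates, and gives in addition $\|\sigma(\Delta)\cdot1-1\|<\gamma$.

Let $T_0=\Delta\,\sigma(\Delta)$. Then $\|T_0\|\le1$ and $\|T_0\cdot1-1\|<2\gamma$. For $u\in F$, both $[u]T_0$ and $T_0[u]=\Delta\,\sigma([u^*]\Delta)$ are within $\gamma$ of $T_0$. Put $z_{ij}=a_ia_j^*$. Since $z_{ij}^*=z_{ji}$,
\[
T_0=\sum_{i,j}z_{ij}\otimes z_{ij}^*=\sum_{i,j}\big(\operatorname{Re}z_{ij}\otimes\operatorname{Re}z_{ij}+\operatorname{Im}z_{ij}\otimes\operatorname{Im}z_{ij}\big).
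\]
Take for the $b_\alpha$ these real and imaginary parts together with $(1-T_0\cdot1)^{1/2}$. Then $\sum_\alpha b_\alpha^2=1$ and $\|T-T_0\|<2\gamma$, which gives the estimates.
\end{proof}

For a column $b\in A_{\mathrm{sa}}^N$ put $|b|=\|\sum_\alpha b_\alpha^2\|^{1/2}$. Real $N\times N$ matrices act on such columns, and $|Mb|\le\|M\||b|$. Orthogonal matrices leave the tensor $\sum_\alpha b_\alpha\otimes b_\alpha$ unchanged. The next lemma is an approximate converse. It is a real version of an argument in \cite{KOS} and \cite{Ozawa-unitary}.

\begin{lemma}\label{lem: rotation}
Let $b,b'\in A_{\mathrm{sa}}^n$ satisfy $\|\sum_\alpha b_\alpha\otimes b_\alpha-\sum_\alpha b'_\alpha\otimes b'_\alpha\|\le\delta$. Let $N>2n$ and extend $b$ and $b'$ by zeros to columns of length $N$. Then there is $O\in\SO(N)$ such that $|b'-Ob|\le\delta^{1/2}$.
\end{lemma}
\begin{proof}
Every real $n\times n$ contraction $C$ is the upper left corner of some $O\in\SO(N)$. For such $O$ the element $\sum_\alpha(b'-Ob)_\alpha^2$ is equal to
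\[
\Phi(C)=\sum_\alpha \big(b_\alpha^2+(b'_\alpha)^2\big)-\sum_{\alpha,\beta\le n}C_{\alpha\beta}(b'_\alpha b_\beta+b_\beta b'_\alpha).
\]
Thus $\Phi$ is an affine map with positive values. By the minimax theorem it is enough to find, for each state $\varphi$, a contraction $C$ with $\varphi(\Phi(C))\le\delta$.

Let $\mathcal H$ be the real Hilbert space obtained from $A_{\mathrm{sa}}$ and the form $\operatorname{Re}\varphi(xy)$. Let $B,B'\colon\R^n\to\mathcal H$ send the standard basis to $(b_\alpha)$ and $(b'_\alpha)$, and put $R=BB^*$ and $R'=B'(B')^*$. The canonical map from $A$ to the complexification of $\mathcal H$ is contractive, so $\|R-R'\|_1\le\delta$. Take polar decompositions $B=R^{1/2}V$ and $B'=(R')^{1/2}V'$, and let $C=(V')^*V$. By the Powers-St\o rmer inequality,
\begin{align*}
\varphi(\Phi(C))&=\tr R+\tr R'-2\tr\big((R')^{1/2}R^{1/2}\big)\\
&=\|R^{1/2}-(R')^{1/2}\|_2^2\le\|R-R'\|_1\le\delta.\qedhere
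\end{align*}
\end{proof}

\subsection{Semicircular families}
Let $\nu$ be the semicircle law on $[-2,2]$. Its Fourier transform is the Bessel quotient $J_1(2t)/t$, so we may fix $\theta>0$ such that $\int e^{i\theta s}\,d\nu(s)=0$. The following lemma combines Powers' averaging argument \cite{Powers} with the principle of random decoupling from quantum control (cf.\ \cite{Viola-Knill}).

\begin{lemma}\label{lem: decoupling}
Let $V_1,\dots,V_m$ be isometries with orthogonal ranges in a unital C*-algebra, and put $w_j=\exp(i\theta(V_j+V_j^*))$. Let $v$ be a unitary such that
\[
\|v-1\|\le\lambda/m,\qquad\|V_j^*(v-1)V_j\|\le\beta,\qquad V_j^*vV_k=0\quad(j\ne k).
\]
Then
\[
\|w_1vw_2v\cdots w_mv-w_1w_2\cdots w_m\|\le(1+\lambda)(2\lambda m^{-1/2}+m\beta).
\]
\end{lemma}
\begin{proof}
The polynomials $p_0=1$, $p_1=s$, $p_{r+1}=sp_r-p_{r-1}$ are orthonormal for $\nu$. If $V_j^*x=0$ then $p_r(V_j+V_j^*)x=V_j^rx$ by induction. Hence
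\[
(1-V_jV_j^*)f(V_j+V_j^*)x=\Big(\int f\,d\nu\Big)x
\]
for all polynomials $f$, and so for all continuous $f$. By the choice of $\theta$, the relation $V_j^*x=0$ implies $w_jx=V_jV_j^*w_jx$. Let $P=1-\sum_jV_jV_j^*$. Applying this implication repeatedly, starting from $x=P$, we get $Pw_{j+1}\cdots w_kP=0$ for $j<k$. Thus, with $g_j=w_1\cdots w_j$, the projections $g_jPg_j^*$ are mutually orthogonal.

Put $y=v-1$ and $S_k=\sum_{j\le k}g_jyg_j^*$, and write
\[
y=Py+(1-P)yP+(1-P)y(1-P).
\]
By orthogonality, each of the first two terms contributes at most $m^{1/2}\|y\|$ to the norm of $S_k$. The last term is $\sum_jV_j(V_j^*yV_j)V_j^*$, which has norm at most $\beta$. Therefore
\[
\|S_k\|\le2\lambda m^{-1/2}+m\beta\quad\text{for all }k\le m.
\]
Define unitaries by $R_0=1$ and $R_k=R_{k-1}g_kvg_k^*$. Then $w_1v\cdots w_mv=R_mg_m$, and summation by parts gives
\[
R_m-1=\sum_{k=1}^mR_{k-1}(S_k-S_{k-1})=R_{m-1}S_m-\sum_{k=1}^{m-1}(R_k-R_{k-1})S_k.
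\]
Since $\|R_k-R_{k-1}\|\le\lambda/m$, the lemma follows.
\end{proof}

Let $\ell_1,\dots,\ell_r$ be the creation operators on the full Fock space over $\mathbb C^r$. The operators $s_i=\ell_i+\ell_i^*$ form a free semicircular family $s$. Let $\mathcal S_r$ be the unital C*-algebra that they generate. Fix a free ultrafilter $\omega$ on $\mathbb N$ and denote norm ultrapowers by a subscript $\omega$. The next result is due to Ozawa \cite{Ozawa-unitary}; we include a short proof.

\begin{proposition}\label{prop: embedding}
There is a unital *-homomorphism $\mathcal S_r\to\ZZ_\omega$.
\end{proposition}
\begin{proof}
By \cite{HT} there are self-adjoint $r$-tuples $X_p$ in $\M_p$ that converge strongly to $s$. This means that the norms and normalized traces of all polynomials converge. Let $G_p$ be an $r$-tuple of independent GUE matrices in $\M_p\otimes\M_{p+1}$. By \cite{Male}, almost surely both $(X_p\otimes1,G_p)$ and $(1\otimes X_{p+1},G_p)$ converge strongly to a free semicircular family with $2r$ members. Fix such a sample and set
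\[
Y_p(t)=\begin{cases}
\cos t\,(X_p\otimes1)+\sin t\,G_p,&0\le t\le\pi/2,\\
\cos t\,(1\otimes X_{p+1})+\sin t\,G_p,&\pi/2\le t\le\pi.
\end{cases}
\]
Semicircular families are invariant under rotations, so $Y_p(t)$ converges strongly to $s$ for each $t$. By equicontinuity, the norm of each polynomial converges uniformly in $t$. Finally, $Y_p$ lies in the prime dimension drop algebra $Z_{p,p+1}$, which embeds unitally in $\ZZ$ by \cite{Jiang-Su}.
\end{proof}

\section{Main results}

\subsection{Reduction to dimension one}
Here we prove the statements of Theorem \ref{thm: main} about gauge groups and type I algebras.

\begin{definition}
A metric group $H$ is metrically contractible if there is a continuous map $[0,1]\times H\to H$, $(t,x)\mapsto c_t(x)$, such that $c_0(x)=1$ and $c_1(x)=x$ for all $x$, and each $c_t$ is $1$-Lipschitz.
\end{definition}

No uniform continuity in $t$ is required. The group $PK$ is metrically contractible by means of $c_t(x)(s)=x(ts)$.

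\begin{lemma}\label{lem: step}
If a metric group $H$ is amenable and metrically contractible then so is $\C([0,1],H)$.
\end{lemma}
\begin{proof}
The maps $g\mapsto c_t\circ g$ are $1$-Lipschitz. For fixed $g$ they depend continuously on $t$, because $g$ has compact range. So $\C([0,1],H)$ is metrically contractible.

Let $F\subseteq\C([0,1],H)$ be finite and let $\epsilon>0$. Choose $n$ such that $d(u(s),u(s'))\le\epsilon/2$ whenever $u\in F$ and $|s-s'|\le1/n$. For $x=(x_0,\dots,x_n)\in H^{n+1}$ define
\[
J(x)\Big(\frac{j+t}{n}\Big)=x_j\,c_t(x_j^{-1}x_{j+1}),\qquad 0\le j<n,\quad t\in[0,1].
\]
This is a continuous path with value $x_j$ at $j/n$. By bi-invariance of the metric, the map $J\colon H^{n+1}\to\C([0,1],H)$ is $3$-Lipschitz.

For $u\in F$ put $u_j=u(j/n)$ and $\hat u=(u_0,\dots,u_n)$. At the point $s=(j+t)/n$ we have
\begin{align*}
(uJ(x))(s)&=u(s)\,x_j\,c_t(x_j^{-1}x_{j+1}),\\
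J(\hat ux)(s)&=u_j\,x_j\,c_t(x_j^{-1}u_j^{-1}u_{j+1}x_{j+1}).
\end{align*}
The distance between these two elements is at most
\[
d(u(s),u_j)+d(1,u_j^{-1}u_{j+1})\le\epsilon,
\]
for every $x$. Thus $J$ is $(F,\epsilon)$-equivariant. Since $H^{n+1}$ is amenable, Lemma \ref{lem: criterion} applies.
\end{proof}

\begin{theorem}\label{thm: maps}
If $X$ is a locally compact Hausdorff space and $K$ is a compact Lie group then $G=\C_0(X,K)$ is amenable.
\end{theorem}
\begin{proof}
By Proposition \ref{prop: paths}, Lemma \ref{lem: step}, and induction on the dimension, $\C(Q,PK)$ is amenable for every cube $Q$ in a Euclidean space. Suppose that $0\in Q$, and let
\[
G_Q=\{g\in\C(Q,PK) : g(0)=1\}.
\]
The map $g\mapsto g\,g(0)^{-1}$ from $\C(Q,PK)$ to $G_Q$ is $2$-Lipschitz and commutes with left multiplication by $G_Q$. So $G_Q$ is amenable by Lemma \ref{lem: criterion}. It is also connected, since it is preserved by the contraction.

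Let us show that the identity component $G^\circ$ of $G$ is amenable. Let $\mathfrak k$ be the Lie algebra of $K$. The elements $\exp\circ f$, with $f\in\C_0(X,\mathfrak k)$, form a connected neighborhood of $1$ in $G$. Hence $G^\circ$ is open and is generated by them. Given $f_1,\dots,f_r\in\C_0(X,\mathfrak k)$, choose a cube $Q\subseteq\mathfrak k^r$ containing $0$ and the range of $f=(f_1,\dots,f_r)$. The formula
\[
\phi(g)(x)=g(f(x))(1)
\]
defines a continuous homomorphism $\phi\colon G_Q\to G^\circ$. It sends the element $g_i$ given by $g_i(\xi)(t)=\exp(t\xi_i)$ to $\exp\circ f_i$. So each finite subset of $G^\circ$ lies in the range of such a homomorphism, and $G^\circ$ is amenable by Lemma \ref{lem: criterion}.

Next suppose that $X=Y\setminus\{y\}$, where $Y$ is a finite simplicial complex and $y$ is a vertex. Let $N_k$ be the normal subgroup of $G$ of maps that are equal to $1$ on the $k$-skeleton, and let $\Gamma_k$ be its image in $G/G^\circ$. Since $\pi_0(K)$ is finite, the homotopy extension property shows that $\Gamma_0$ has finite index. For $k\ge1$, restriction to the $k$-simplices gives a homomorphism from $N_{k-1}$ to a power of the abelian group $\pi_k(K)$. By homotopy extension again, its kernel is contained in $N_kG^\circ$. Thus $\Gamma_{k-1}/\Gamma_k$ is abelian. It follows that $G/G^\circ$ is virtually solvable, and so $G$ is amenable.

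Finally, let $X$ be arbitrary and let $u_1,\dots,u_r\in G$. Composition with $(u_1,\dots,u_r)\colon X\to K^r$ is a continuous homomorphism
\[
\{g\in\C(K^r,K) : g(1)=1\}\to G
\]
whose range contains $u_1,\dots,u_r$. Its domain is amenable by the previous case, because $K^r$ can be triangulated. One more application of Lemma \ref{lem: criterion} completes the proof.
\end{proof}

The gauge group of a principal $K$-bundle is the group of continuous sections of the bundle associated to the conjugation action of $K$ on itself.

\begin{corollary}\label{cor: gauge}
Let $K$ be a compact Lie group. The gauge group $G$ of a principal $K$-bundle over a compact Hausdorff space $X$ is amenable.
\end{corollary}
\begin{proof}
Cover $X$ by closed sets $X_1,\dots,X_r$ over which the bundle is trivial. Put $Y_i=X_1\cup\dots\cup X_i$, and let $G_i$ be the group of sections that are equal to $1$ on $Y_i$. Then $G_0=G$ and $G_r=\{1\}$. Restriction is a continuous homomorphism $G_{i-1}\to\C_0(X_i\setminus Y_{i-1},K)$ with kernel $G_i$.

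This homomorphism is open. Indeed, an element of the target that is close to $1$ is the exponential of a small section of the Lie algebra bundle over $Y_i$ that vanishes on $Y_{i-1}$. Such a section extends to an equally small section over $X$. The corollary follows from (E) and Theorem \ref{thm: maps} by descending induction on $i$.
\end{proof}

This proves (i) of Theorem \ref{thm: main}. Let $\mathcal D$ denote the class of C*-algebras $A$ for which $\U(A)$ is amenable.

\begin{lemma}\label{lem: permanence}
The class $\mathcal D$ has properties (iii) and (iv) of Definition \ref{def: E}. If every nonzero quotient of $A$ has a nonzero ideal in $\mathcal D$ then $A\in\mathcal D$.
\end{lemma}
\begin{proof}
The homomorphism $\U(A)\to\U(A/I)$ has kernel $\U(I)$. It is open because self-adjoint elements lift with the same norm. So (iii) follows from (E). If $u\in\U(A)$ is close to $1+b$, with $b$ in a subalgebra $B$, then $u$ is close to $(1+b)|1+b|^{-1}\in\U(B)$. So (iv) follows from Lemma \ref{lem: criterion}.

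By (iv) and Zorn's lemma, every C*-algebra $A$ has an ideal $I$ that is maximal among its ideals in $\mathcal D$. By (iii), no nonzero ideal of $A/I$ belongs to $\mathcal D$. This gives the last statement.
\end{proof}

\begin{theorem}\label{thm: type I}
If $A$ is a type I C*-algebra then $\U(A)$ is amenable.
\end{theorem}
\begin{proof}
We have $\C_0(X,\M_n)\in\mathcal D$ by Theorem \ref{thm: maps} applied to $K=\U(n)$. A nonzero subhomogeneous algebra has a nonzero homogeneous ideal. Since homogeneous algebras are locally trivial \cite{Fell}, it has a nonzero ideal of the form $\C_0(X,\M_n)$. By Lemma \ref{lem: permanence}, all subhomogeneous algebras belong to $\mathcal D$.

Let $B$ be a nonzero quotient of $A$. It contains a nonzero positive element $a$ of rank at most one in every irreducible representation (\cite[Section 6.1]{Pedersen}). Let $x_1,\dots,x_r$ belong to the algebraic ideal generated by $a$. The rank of $b=\sum_i(x_i^*x_i+x_ix_i^*)$ is bounded over all irreducible representations. So $\overline{bBb}$ is subhomogeneous, and it contains $x_1,\dots,x_r$. By Lemma \ref{lem: permanence}, the closed ideal generated by $a$ belongs to $\mathcal D$, and hence so does $A$.
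\end{proof}

\subsection{$\ZZ$-stable C*-algebras}
For a unital C*-algebra $A$ let
\[
\mathfrak d(A)=\{a-pap^* : a\in A_{\mathrm{sa}},\ p\in\U(A)\}.
\]
Let $\D(A)$ be the closed subgroup of $\U(A)$ generated by $\{e^{ih} : h\in\mathfrak d(A)\}$. It is a normal subgroup.

\begin{proposition}\label{prop: equivariant}
Let $A$ be a unital nuclear C*-algebra with the QTS property. Let $E\subseteq\mathfrak d(A)$ be finite, let $F=\{e^{ih}\otimes1 : h\in E\}$, and let $\epsilon>0$. Then there is $m$ such that, for all large $N$, there is a $3\theta m$-Lipschitz $(F,\epsilon)$-equivariant map $\SO(N)^m\to\U(A\otimes\ZZ)$.
\end{proposition}
\begin{proof}
Write each $h\in E$ as $a_h-p_ha_hp_h^*$, and fix $\lambda$ with $2\|a_h\|\le\lambda$ for all $h$. Choose first $m$ and then $\delta>0$ so that
\begin{equation}\label{eq: constants}
2\theta m(2\delta)^{1/2}+(1+\lambda)\big(2\lambda m^{-1/2}+\delta\lambda+\lambda^2/m\big)<\epsilon.
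\end{equation}
Let $b=(b_1,\dots,b_n)$ and $T$ be given by Lemma \ref{lem: diagonal} for $\delta$ and for the unitaries $p_h$ and $e^{ijh/m}$, where $h\in E$ and $j$ is an integer with $|j|\le m$. Then
\begin{equation}\label{eq: Th}
\|T\cdot h\|=\|(T-T[p_h])\cdot a_h\|\le\delta\lambda.
\end{equation}
Let $N>2n$ and extend $b$ by zeros to a column of length $N$.

We first construct a map into $\U(A\otimes\mathcal S_{mN})$, identifying $A$ with $A\otimes1$. Label the creation operators as $\ell_{j,\alpha}$, with $j\le m$ and $\alpha\le N$. For $c\in A_{\mathrm{sa}}^N$ put
\[
\ell_j(c)=\sum_\alpha c_\alpha\otimes\ell_{j,\alpha},\qquad
s_j(c)=\ell_j(c)+\ell_j(c)^*=\sum_\alpha c_\alpha\otimes s_{j,\alpha}.
\]
For $x\in A$ we have
\begin{equation}\label{eq: Toeplitz}
\ell_j(c)^*x\,\ell_j(c)=\sum_\alpha c_\alpha xc_\alpha,\qquad
\ell_j(c)^*x\,\ell_l(c')=0\quad(j\ne l).
\end{equation}
In particular $\|s_j(c)\|\le2|c|$. For $k=(k_1,\dots,k_m)\in\SO(N)^m$ define
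\[
w_j(k)=\exp\big(i\theta s_j(k_j^{-1}b)\big),\qquad J(k)=w_1(k)\cdots w_m(k).
\]

Fix $h\in E$. Put $u=e^{ih}$, $v=e^{-ih/m}$, and $u_j=uv^{j-1}$ for $1\le j\le m$. The tensor associated to the column $u_jbu_j^*$ is $[u_j]T[u_j^*]$, which is within $2\delta$ of $T$. By Lemma \ref{lem: rotation} there are $O_j\in\SO(N)$ such that $|O_jb-u_jbu_j^*|\le(2\delta)^{1/2}$. Let $\hat u=(O_1^{-1},\dots,O_m^{-1})$. Since $k_j^{-1}$ acts isometrically on columns and commutes with conjugation by $u_j$,
\[
\|w_j(\hat uk)-u_jw_j(k)u_j^*\|\le2\theta(2\delta)^{1/2}.
\]
Now $u_1=u$ and $u_j^*u_{j+1}=v=u_m^*$. Taking the product over $j$ we get
\begin{equation}\label{eq: product}
\|J(\hat uk)-u\,w_1(k)v\,w_2(k)v\cdots w_m(k)v\|\le2\theta m(2\delta)^{1/2}.
\end{equation}

Let $V_j=\ell_j(k_j^{-1}b)$. By \eqref{eq: Toeplitz}, for $x\in A$ we have $V_j^*xV_j=T\cdot x$, and $V_j^*xV_l=0$ if $j\ne l$. Since $T\cdot1=1$, the $V_j$ are isometries with orthogonal ranges. Also $\|v-1\|\le\lambda/m$ and $\|v-1+ih/m\|\le\lambda^2/m^2$. By \eqref{eq: Th}, Lemma \ref{lem: decoupling} applies with $\beta=\delta\lambda/m+\lambda^2/m^2$. Together with \eqref{eq: product} and \eqref{eq: constants} it gives
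\begin{equation}\label{eq: equivariance}
\sup_k\|J(\hat uk)-uJ(k)\|<\epsilon.
\end{equation}

It remains to replace $\mathcal S_{mN}$ by $\ZZ$. By Proposition \ref{prop: embedding} and the nuclearity of $A$, there is a *-homomorphism $\pi\colon A\otimes\mathcal S_{mN}\to(A\otimes\ZZ)_\omega$ that is the canonical inclusion on $A$ and maps $\mathcal S_{mN}$ into $\ZZ_\omega$. Lift each $\pi(s_{j,\alpha})$ to a bounded sequence $(s_{j,\alpha}^{(r)})_r$ of self-adjoint elements of $\ZZ$. Use these in place of $s_{j,\alpha}$ to define $s_j^{(r)}(c)$ and $J_r\colon\SO(N)^m\to\U(A\otimes\ZZ)$.

The sequence $(J_r(k))_r$ represents $\pi(J(k))$, and the maps $J_r$ are equicontinuous on a compact space. Hence, for $r$ in a set belonging to $\omega$, the map $J_r$ satisfies \eqref{eq: equivariance} for all $h\in E$. The linear maps $M\mapsto s_j(Mb)$ on the finite dimensional space $\M_N(\R)$ have norm at most $2$. So we may choose such an $r$ for which the maps $M\mapsto s_j^{(r)}(Mb)$ have norm at most $3$. Then $J_r$ is $3\theta m$-Lipschitz.
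\end{proof}

\begin{theorem}\label{thm: Z}
For a unital C*-algebra $A$ with $A\cong A\otimes\ZZ$ the following are equivalent:
\begin{itemize}
\item[(i)] $A$ is nuclear and has the QTS property;
\item[(ii)] every continuous action of $\U(A)$ on a nonempty compact Hausdorff space has a point fixed by $\D(A)$;
\item[(iii)] $\U(A)$ is amenable.
\end{itemize}
\end{theorem}
\begin{proof}
(i)$\Rightarrow$(ii). Since $\ZZ\cong\ZZ^{\otimes\infty}$ by \cite{Jiang-Su}, the algebra $A$ is the closure of an increasing sequence of unital subalgebras $A_n\cong A$ with $A_{n+1}=A_n\otimes\ZZ$. By Proposition \ref{prop: equivariant}, the set
\[
S=\bigcup_n\{e^{ih} : h\in\mathfrak d(A_n)\}
\]
satisfies the hypothesis of Lemma \ref{lem: concentration}. It generates a dense subgroup of $\D(A)$, so (ii) follows.

(ii)$\Rightarrow$(iii). Let $a\in A_{\mathrm{sa}}$, $p\in\U(A)$, and $h=a-pap^*$. By the Trotter product formula,
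\[
pe^{ia}p^*=\lim_r\big(e^{ia/r}e^{-ih/r}\big)^r\in e^{ia}\D(A).
\]
Thus $\U_0(A)/\D(A)$ is central in $\U(A)/\D(A)$. By Jiang's theorem \cite{Jiang}, $\ZZ$-stability implies that $\U(A)/\U_0(A)\cong\mathrm K_1(A)$, which is abelian. Hence $\U(A)/\D(A)$ is solvable.

Consider a continuous affine action of $\U(A)$ on a nonempty compact convex set. The points fixed by $\D(A)$ form a nonempty compact convex set on which $\U(A)/\D(A)$ acts. So there is a point fixed by $\U(A)$.

(iii)$\Rightarrow$(i). This implication is known and does not use $\ZZ$-stability. The group $\U(A)$ is amenable also in the weak topology, so $A$ is nuclear by \cite{Paterson}. A fixed point for the conjugation action on the state space of a nonzero quotient is a tracial state.
\end{proof}

Theorems \ref{thm: type I} and \ref{thm: Z} and Lemma \ref{lem: permanence} show that $\mathcal E\subseteq\mathcal D$. Together with the last implication above, this proves (ii) of Theorem \ref{thm: main}. The next corollary contains (iii).

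\begin{corollary}
Let $A$ be a simple unital nuclear $\ZZ$-stable C*-algebra with a unique tracial state $\tau$. Then the closure of $\Ad(\U_0(A))$ in $\Aut(A)$ is extremely amenable. In particular, $\Aut(\ZZ)$ is extremely amenable.
\end{corollary}
\begin{proof}
Let $a\in A_{\mathrm{sa}}$. By (O), the element $a-\tau(a)1$ lies in the closed convex hull of $\mathfrak d(A)$. The Trotter formula gives $e^{-i\tau(a)}e^{ia}\in\D(A)$. Hence $\Ad(\U_0(A))=\Ad(\D(A))$.

The maps constructed in Proposition \ref{prop: equivariant} take values in the identity component. So the proof of (i)$\Rightarrow$(ii) in Theorem \ref{thm: Z} applies equally to actions of $\U_0(A)$. Composing a given action with the continuous homomorphism $\Ad$, we obtain a point fixed by $\Ad(\U_0(A))$, and therefore by its closure.

For $A=\ZZ$ this closure is $\Aut(\ZZ)$, because $\U(\ZZ)$ is connected and every automorphism of $\ZZ$ is approximately inner (\cite{Jiang, Jiang-Su}).
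\end{proof}

\subsection{Strong amenability}
The last statement of Theorem \ref{thm: main} requires only Lemma \ref{lem: diagonal}. We combine it with the fact that a quantum dynamical semigroup with self-adjoint coefficients is a limit of averages of inner automorphisms (cf.\ \cite{KM} for matrix algebras).

\begin{theorem}
A unital C*-algebra $A$ is strongly amenable if and only if it is nuclear and has the QTS property.
\end{theorem}
\begin{proof}
The forward implication is known. An amenable C*-algebra is nuclear by \cite{Connes}. Let $(\Delta_i)$ be an approximate diagonal in the convex hull of the elements $[u]$, and let $\varphi$ be a state that vanishes on an ideal. Then any cluster point of the states $x\mapsto\varphi(\sigma(\Delta_i)\cdot x)$ is a tracial state that vanishes on the same ideal.

Suppose that $A$ is nuclear and has the QTS property. The closed convex hull $\mathcal C$ of $\{[u] : u\in\U(A)\}$ in $A\hat\otimes A$ is closed under multiplication, and $\Delta\cdot1=1$ for all $\Delta\in\mathcal C$. Given a finite set $F\subseteq\U(A)$ and $\delta>0$, take $b_1,\dots,b_n$ and $T$ as in Lemma \ref{lem: diagonal}. For self-adjoint $a$,
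\[
\tfrac12\big([e^{ita}]+[e^{-ita}]\big)=1+t^2\big(a\otimes a-\tfrac12a^2\otimes1-\tfrac12\,1\otimes a^2\big)+O(t^4).
\]
Multiply these elements for $a=b_1,\dots,b_n$. Since $\sum_\alpha b_\alpha^2=1$, we obtain an element of $\mathcal C$ of the form $1+t^2(T-1)+O(t^4)$. Fix $s>0$, put $t^2=s/r$, take the $r$-th power, and let $r\to\infty$. This shows that
\[
\Delta=\exp(s(T-1))=e^{-s}\sum_{k\ge0}\frac{s^k}{k!}\,T^k
\]
belongs to $\mathcal C$. For $u\in F$,
\[
\|[u]\Delta-\Delta\|\le2e^{-s}+\delta e^{-s}\sum_{k\ge1}\frac{s^k(1+\delta)^{k-1}}{k!}\le2e^{-s}+\delta e^{s\delta}.
\]
The right side can be made arbitrarily small by choosing first $s$ and then $\delta$. Approximating $\Delta$ by convex combinations of elements $[u]$ gives the required approximate diagonal.
\end{proof}

\end{document}
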